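# The PER model of System F is not parametric, but is fully complete for positive types

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the PER model of System F, a polymorphic element is a single program that works at every type. We show that this uniformity does not imply Reynolds's relational parametricity. Over every nontrivial partial combinatory algebra, the model is neither parametric nor fully abstract. In Kleene's model, some closed type even has a dinatural element that is not logically related to itself. Nevertheless, Kleene's model is fully and faithfully complete for all closed positive types, including all ML types. Every Church-encoded inductive type in it is an initial algebra, whereas the encoding of streams is not a final coalgebra.

## 1. Introduction

Realizability interprets $\forall X$ by intersection: one program must serve for every $X$. Reynolds [Re] asks instead that a polymorphic element preserve all relations between types. How much of the second condition follows from the first? This question motivates Pistone's study [Pi] of realizability by λ-terms. Its classical form concerns the model of partial equivalence relations (PERs) over Kleene's algebra $K_1$. There, realizers are arbitrary programs and may inspect the code of their arguments.

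### Previous results

**Parametricity.** Bainbridge, Freyd, Scedrov and Scott [BFSS] obtained a parametric model by cutting down the intersections. Freyd, Robinson and Rosolini [FRR1, FRR2] studied dinaturality of uniform families and showed that, in a PER setting, it coincides with invariance under isomorphism. Rummelhoff [Ru] constructed a particular combinatory algebra whose PER model has nonstandard natural numbers, and so is not parametric. I know of no earlier determination of whether the unmodified model over $K_1$ is parametric.

**Full abstraction.** Pierce asked for two observationally equivalent System F terms with different denotations in Kleene's model. Loader answered for a calculus of inductive types and remarked that the question for System F seemed difficult [PL].

**Completeness.** In Kleene's model, Freyd [Fr] proved that the polymorphic natural numbers are standard. Hyland, Robinson and Rosolini [HRR] extended this to the algebraic types, which encode first-order term algebras.

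Full completeness for all ML types, the universal closures of simple types, has been obtained in models built for the purpose. These include PERs over an algebra of partial involutions [AL] and game models [AJ, Hu]; the model of [Hu] covers all of System F.

When the realizers are themselves λ-terms, completeness for positive types is due to Farkh and Nour [FN] and, for a general class of semantics, to Pistone [Pi]. Those proofs use free variables as generic arguments, which $K_1$ does not have.

### Results

A type is *positive* if all its quantifiers occur positively. We write $[\![\sigma]\!]$ for the PER interpreting $\sigma$ and $\langle\!\langle\sigma\rangle\!\rangle$ for its relational interpretation. The model is *parametric* if the two agree. Section 2 gives the definitions.

**Theorem A.** *There are closed terms $M,N$ of a closed type $\kappa$ that are observationally equivalent and such that, over every nontrivial partial combinatory algebra, their denotations are related by $\langle\!\langle\kappa\rangle\!\rangle$ but unequal in $[\![\kappa]\!]$. Hence none of these PER models is parametric or fully abstract.*

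Theorem A rests on an elementary failure of invariance under isomorphism. The next theorem shows that this is not the only obstruction, and that even self-relatedness at closed types fails. Theorems B, C and D concern $K_1$.

**Theorem B.** *With the usual encodings of $\mathsf{Nat}$, $\mathsf{Bool}$ and $\exists$, let*
$$\tau=\forall X.\;X\to\big((X\to\mathsf{Nat})\to(\mathsf{Nat}\to X)\to\mathsf{Bool}\big)\to\exists Y.\big(\mathsf{Nat}\to(Y\to Y)\to\mathsf{Bool}\big).$$
*Some $t\in[\![\tau]\!]$ is invariant under isomorphisms in $X$ and dinatural in $X$, yet $(t,t)\notin\langle\!\langle\tau\rangle\!\rangle$.*

**Theorem C.** *Let $\sigma$ be a closed positive type. Every element of $[\![\sigma]\!]$ equals the denotation of exactly one long normal form of type $\sigma$. This normal form is computable from any realizer of the element. Moreover, $\langle\!\langle\sigma\rangle\!\rangle=[\![\sigma]\!]$.*

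**Theorem D.** *Let $T$ be any type in which $X$ occurs only positively, with its other free variables interpreted by arbitrary PERs. Then $\forall X.(T\to X)\to X$ denotes the initial $T$-algebra. In contrast, the existential encoding of Boolean streams is not a final coalgebra.*

In Theorem D, $T$ need not be strictly positive and may contain arbitrary quantifiers. Non-finality of streams in a syntactic model was shown by Geuvers [Ge].

For λ-term realizability, [Pi] also states that closed realizers of *every* type are related to themselves. Theorem B refutes the analogue for Kleene's PER model. We do not use Pistone's statement, whose proof places a variable in the interpretation of every type, including the empty type $\forall X.X$.

## 2. Definitions

Fix a partial combinatory algebra. It is *nontrivial* if it has at least two elements. The algebra $K_1$ is $\mathbb N$ with $e\,a\simeq\varphi_e(a)$. As usual, an abstraction $\lambda x.e$ always denotes an element, and $I=\lambda x.x$.

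A PER is a symmetric transitive relation on the algebra. We write "$a=b$ in $A$" for $(a,b)\in A$, and "$a\in A$" for $(a,a)\in A$. Such statements include the assertion that the expressions are defined. A PER is *discrete* if its classes are singletons. Put
$$A\to B=\{(f,g): fa=gb\text{ in }B\text{ whenever }a=b\text{ in }A\}.$$
A *morphism* from $A$ to $B$ is a class of this PER, and its members *track* it. If $A\subseteq B$ as relations, then $I$ tracks a morphism, called an *inclusion*.

An environment $\eta$ assigns PERs to type variables. Types are interpreted by
$$[\![X]\!]\eta=\eta(X),\qquad [\![\sigma\to\sigma']\!]\eta=[\![\sigma]\!]\eta\to[\![\sigma']\!]\eta,\qquad [\![\forall X.\sigma]\!]\eta=\bigcap_A[\![\sigma]\!]\eta[X:=A].$$
Terms are written without type annotations, and $[\![M]\!]$ is the element denoted by a closed typed term $M$.

A *relation* $R:A\leftrightarrow B$ is a union of products of a class of $A$ with a class of $B$. Each PER is the identity relation on itself. For $R:A\leftrightarrow B$ and $S:A'\leftrightarrow B'$, the relation $R\to S$ consists of the pairs $f\in A\to A'$, $g\in B\to B'$ such that $a\,R\,b$ implies $fa\,S\,gb$.

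Given an assignment $\xi$ of relations to variables, define $\langle\!\langle\sigma\rangle\!\rangle\xi$ by the same three clauses as above. The intersection now ranges over all relations between all PERs. The model is *parametric* if $\langle\!\langle\sigma\rangle\!\rangle\eta=[\![\sigma]\!]\eta$ for all $\sigma$ and $\eta$. This is Reynolds's identity extension property.

We use two standard facts [Re, BFSS]. The interpretation is sound for typing and β-conversion. The *abstraction theorem* holds: if $M$ is closed of closed type $\sigma$, then $\langle\!\langle\sigma\rangle\!\rangle$ relates $[\![M]\!]$ to itself.

Closed terms $M,N:\sigma$ are *observationally equivalent* if $CM$ and $CN$ have the same normal form for every closed $C:\sigma\to\mathsf{Bool}$.

## 3. Proof of Theorem A

Let $\mathbf 1=\forall W.W\to W$ and
$$\chi=\forall X.(Z\to X)\to(X\to Z)\to Y,\qquad \kappa=\forall Z\,\forall Y.\;\chi\to Y.$$
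With $K=\lambda z.\lambda w.z$ and $L=\lambda f.fI$, put
$$M=\lambda t.\,t\,I\,I,\qquad N=\lambda t.\,t\,K\,L.$$
Both have type $\kappa$. We instantiate $X$ by $Z$ in $M$, and by $\mathbf 1\to Z$ in $N$.

**The terms are related.** Interpret $Z$ by $R:A\leftrightarrow B$ and $Y$ by any relation $R'$. Suppose $t,t'$ are related at $\chi$. Define $S:A\leftrightarrow([\![\mathbf 1]\!]\to B)$ by letting $a\,S\,f$ hold iff $a\,R\,(fI)$. Then $(I,K)\in R\to S$ and $(I,L)\in S\to R$. Hence $(tII,\;t'KL)\in R'$, as required.

By the abstraction theorem, $CM$ and $CN$ have related denotations for every closed $C:\kappa\to\mathsf{Bool}$. The two Church Booleans are unrelated, as the identity relation on a two-element discrete PER shows. So $M$ and $N$ are observationally equivalent.

**Their denotations differ.** Interpret $Z$ by the discrete PER $D$ on the whole algebra. Let $p$ be a pairing combinator, and put
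$$P=\{p\,i\,j:\ ia=a=ja\text{ for all }a\}.$$
Interpret $Y$ by the PER whose classes are $P$ and its complement.

We claim that $p\in[\![\chi]\!]$. Suppose that $i=i'$ in $D\to A$, that $j=j'$ in $A\to D$, and that $pij\in P$. Since $i$ and $j$ compute the identity, $D\subseteq A\subseteq D$. Thus $A=D$, so $i'$ and $j'$ also compute the identity and $pi'j'\in P$. By symmetry the claim follows.

Now $[\![M]\!]p\in P$. If also $[\![N]\!]p\in P$, then $KI=I$. This gives $b=Ib=KIb=I$ for every $b$, contradicting nontriviality. ∎

## 4. When uniformity implies invariance under isomorphism

From now on the algebra is $K_1$. We write $\mathbb N$ also for the discrete PER on all numbers, and $\langle-,-\rangle$ for a computable pairing bijection.

Fix a variable $X$ and interpretations of the other variables. Let $\sigma(A,B)$ be the interpretation of $\sigma$ with $A$ at the negative occurrences of $X$ and $B$ at the positive ones. Put $\sigma(A)=\sigma(A,A)$. For numbers $f,g$ and variables $Y\ne X$, define
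$$X[f,g]=g,\qquad Y[f,g]=I,\qquad(\forall Y.\sigma)[f,g]=\sigma[f,g],$$
$$(\sigma\to\sigma')[f,g]=\lambda u.\lambda a.\ \sigma'[f,g]\big(u\,(\sigma[g,f]\,a)\big).$$
These codes are computable from $f,g$ and **do not depend on any PER**. Induction on $\sigma$ gives the usual functorial properties [BFSS]:

- **(T1)** If $A'\subseteq A$ and $B\subseteq B'$, then $\sigma(A,B)\subseteq\sigma(A',B')$.
- **(T2)** If $f:A'\to A$ and $g:B\to B'$, then $\sigma[f,g]:\sigma(A,B)\to\sigma(A',B')$. This morphism depends only on the morphisms tracked by $f,g$. The construction preserves identities and composition.

For a list of types $\Gamma$, we use the same notation componentwise. If $u$ is a list, $t\,u$ means $t\,u_1\cdots u_n$.

Let $Q$ be the identity functor or a constant functor on PERs. A *family* is a number $t$ that tracks a morphism $\Gamma(A)\to Q(A)$ for every $A$. Let $g:A\to B$ be an isomorphism with inverse $f$. We call $\Gamma[f,g]u$ the *transport* of $u\in\Gamma(A)$. The family $t$ is *invariant along $g$* if
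$$Q(g)(t\,u)=t\,(\Gamma[f,g]u)\quad\text{in }Q(B)\qquad\text{for all }u\in\Gamma(A).$$
By (T2), the isomorphisms along which $t$ is invariant are closed under composition and inverse.

The next three lemmas belong to the circle of ideas of [FRR1, FRR2], and no novelty is claimed for them.

**Lemma 1.** *Every family is invariant along any isomorphism that is an inclusion.*

*Proof.* Let $r$ track the inverse of $A\subseteq B$. Then $r$ also tracks the identity of $A$, so $\Gamma[r,I]u=u$ in $\Gamma(A)$. Applying $t$ gives equality in $Q(A)\subseteq Q(B)$. ∎

Call a PER *small* if its domain is disjoint from some infinite decidable set. Every PER is isomorphic to a small one, by doubling its codes.

**Lemma 2.** *Every family is invariant along any isomorphism $g:A\to B$ between small PERs.*

*Proof.* First suppose that a decidable set $P$ contains the domain of $A$ and misses that of $B$. Let $r$ act as $g$ on $P$ and as the identity elsewhere. On the union of the two domains, put $c=c'$ in $C$ iff $rc=rc'$ in $B$. The inclusions $A\subseteq C$ and $B\subseteq C$ are isomorphisms, with inverses $g^{-1}r$ and $r$. The first inclusion followed by the inverse of the second is $g$, so Lemma 1 applies.

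In general, choose disjoint infinite decidable sets $P,P'$ missing the domains of $A,B$ respectively. Make isomorphic copies $A'$ of $A$ inside $P$ and $B'$ of $B$ inside $P'$. Then $g$ factors as $A\to A'\to B'\to B$, and the first case applies to each factor. ∎

**Lemma 3.** *Let $Q$ be constant and let $t$ be invariant along all isomorphisms. Then $t$ is dinatural: for $h:A\to B$ and $w\in\Gamma(B,A)$,*
$$t(\Gamma[h,I]w)=t(\Gamma[I,h]w)\quad\text{in }Q.$$

*Proof.* Let $B'$ relate $\langle a,b\rangle$ and $\langle a',b'\rangle$ when $b=b'$ in $B$. Let $A'\subseteq B'$ require in addition that $a=a'$ in $A$ and $b=ha$ in $B$. The map $\gamma:a\mapsto\langle a,ha\rangle$ is an isomorphism $A\to A'$. The second projection $\pi$ is an isomorphism $B'\to B$, and $\pi\gamma=h$.

Put $w'=\Gamma[\pi,\gamma]w\in\Gamma(B',A')$. By (T1), $w'$ belongs to both $\Gamma(A')$ and $\Gamma(B')$. In $\Gamma(A')$ it equals the transport of $\Gamma[h,I]w$ along $\gamma$. In $\Gamma(B')$ it equals the transport of $\Gamma[I,h]w$ along $\pi^{-1}$. So both sides of the equation equal $t\,w'$. ∎

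Section 3 shows that smallness cannot be dropped from Lemma 2 for an arbitrary constant target. The key to Theorems C and D is that it can be dropped when the target is the quantified variable. A failure of invariance would itself supply the infinite decidable set needed to apply Lemma 2.

**Proposition 4.** *If $Q$ is the identity functor or the constant $\mathbb N$, then every family is invariant along every isomorphism.*

*Proof.* It suffices to treat $g:A\to B$ with $B$ small. Let $f$ be its inverse, fix $u\in\Gamma(A)$, and put
$$a=t\,u,\qquad b=Q(f)\big(t(\Gamma[f,g]u)\big).$$
Suppose that $a\ne b$ in $Q(A)$.

For a machine $e$, define
$$j_e(n)=\begin{cases}2n&\text{if $e$ halts within $n$ steps},\\ n&\text{otherwise.}\end{cases}$$
This function is strictly increasing. It therefore has a total left inverse $k_e$, computable uniformly in $e$. Let $A_e$ be the image of $A$ under $j_e$, so that $j_e:A\to A_e$ is an isomorphism. The function
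$$v(e)=Q(k_e)\big(t(\Gamma[k_e,j_e]u)\big)$$
is total and computable.

If $e$ does not halt, then $j_e$ and $k_e$ are the identity, so $v(e)=a$ in $Q(A)$. If $e$ halts, then $A_e$ omits all large odd numbers and is small. Lemma 2, applied to $gk_e:A_e\to B$, then gives $v(e)=b$ in $Q(A)$.

Thus $V=\{v(e):e\text{ halts}\}$ is a computably enumerable subset of the class of $b$, and $e$ halts iff $v(e)\in V$. Since the halting problem is undecidable, $V$ is infinite. If $Q=\mathbb N$, this is already a contradiction.

Suppose $Q(A)=A$. Choose an infinite decidable $P\subseteq V\setminus\{b\}$, and let $A'$ be $A$ with the elements of $P$ removed. Then $A'$ is small. The inclusion $A'\subseteq A$ is an isomorphism, whose inverse sends $P$ to $b$ and fixes everything else. By Lemmas 1 and 2, $t$ is invariant along $g$. Hence $a=b$ in $A$, a contradiction. ∎

Let $r$ be partial computable and $s$ total computable, with $r(sa)=a$ for all $a$. Put
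$$A^r=\{(c,c'):rc=rc'\text{ in }A\}.$$
Then $s:A\to A^r$ is an isomorphism with inverse $r$. Proposition 4 gives the following.

**Corollary 5.** *Let $t$ be a family with $Q$ the identity, and let $u\in\Gamma(A)$. If $w=\Gamma[r,s]u$ in $\Gamma(A^r)$, then $r(t\,w)=t\,u$ in $A$.*

## 5. Proof of Theorem C

### 5.1 Sequents and normal forms

Positive types $\sigma$ and negative types $\rho$ are generated by
$$\sigma::=X\mid\rho\to\sigma\mid\forall X.\sigma,\qquad\qquad\rho::=X\mid\sigma\to\rho.$$
Given a positive type $\sigma$, rename its bound variables to be fresh and delete the quantifiers on its right spine. The result has the form $\sigma^\circ=\rho_1\to\dots\to\rho_l\to Z$ with each $\rho_k$ negative. The operation $A\to(-)$ preserves nonempty intersections. Therefore $[\![\sigma]\!]\eta$ is the intersection of the interpretations of $\sigma^\circ$ over all values of the deleted variables.

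A *sequent* $\Gamma\vdash X$ consists of a variable $X$ and a list $\Gamma=(\rho_1,\dots,\rho_n)$ of negative types. Put
$$\mathcal U(\Gamma\vdash X)=\bigcap_\eta[\![\rho_1\to\dots\to\rho_n\to X]\!]\eta.$$
Write
$$\rho_i=\sigma_{i1}\to\dots\to\sigma_{im_i}\to X_i,\qquad\sigma_{ij}^\circ=\Delta_{ij}\to Z_{ij},$$
where $\Delta_{ij}$ is a list of $l_{ij}$ negative types. The deleted variables are fresh for $\Gamma$, so
$$\bigcap_\eta[\![\Gamma\to\sigma_{ij}]\!]\eta=\mathcal U(\Gamma,\Delta_{ij}\vdash Z_{ij}).\tag{1}$$

The *long normal forms* of $\Gamma\vdash X$ are defined inductively. They are the terms
$$x_i\,(\lambda x_{n+1}\dots x_{n+l_{i1}}.N_1)\cdots(\lambda x_{n+1}\dots x_{n+l_{im_i}}.N_{m_i}),$$
where $X_i=X$ and each $N_j$ is a long normal form of $\Gamma,\Delta_{ij}\vdash Z_{ij}$.

Let $\sigma$ be closed and positive, with $\sigma^\circ=\Gamma\to X$. Then $[\![\sigma]\!]=\mathcal U(\Gamma\vdash X)$. The long normal forms of $\sigma$ are the terms $\lambda x_1\dots x_n.N$, with $N$ a long normal form of $\Gamma\vdash X$. They have type $\sigma$ in System F, since freshness justifies each $\forall$-introduction.

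Let $\top$ denote the PER that relates all numbers, and also the environment with this constant value.

### 5.2 Every uniform element has a head variable

**Lemma 6.** *Let $\Gamma$ be a list of negative types. Suppose $c$ tracks a morphism $[\![\Gamma]\!]\eta\to\mathbb N$ for every $\eta$. Then $c\,u$ has the same value for all $\eta$ and all $u\in[\![\Gamma]\!]\eta$.*

*Proof.* Take $r=\lambda e.\,e\,0$ and $s=\lambda a.\lambda z.a$. For each free variable $Y$ of $\Gamma$ in turn, replace $\eta(Y)$ by $\eta(Y)^r$ and transport $u$. By Proposition 4 this does not change $c\,u$. So we may assume that every $\eta(X_i)$ has the form $A^r$.

Put
$$u_i^*=\lambda a_1\dots a_{m_i}\,z.\ u_i\,a_1\cdots a_{m_i}\,z.$$
Equality in $A^r$ depends only on the result of applying a code to $0$. Hence $u^*=u$ in $[\![\Gamma]\!]\eta$.

Each $u_i^*$ is defined on every list of $m_i$ numbers, so also $u^*\in[\![\Gamma]\!]\top$. This PER has a single class. Therefore $c\,u=c\,u^*$ is the unique value of $c$ on $[\![\Gamma]\!]\top$. ∎

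Decomposition into a head variable and its arguments is the usual route to full completeness, as in [AL]. Here we obtain it by running $t$ on arguments that record a call instead of performing it.

**Lemma 7.** *Let $t\in\mathcal U(\Gamma\vdash X)$. There are an index $i$ with $X_i=X$ and elements $t_j\in\mathcal U(\Gamma,\Delta_{ij}\vdash Z_{ij})$ such that, for all $\eta$ and all $u\in[\![\Gamma]\!]\eta$,*
$$t\,u=u_i\,(t_1u)\cdots(t_{m_i}u)\quad\text{in }\eta(X).\tag{2}$$

*Proof.* Let $J=\{i:X_i=X\}\subseteq\{1,\dots,n\}$. Call $i$ the *tag* of $\langle i,b\rangle$, and fix a decidable coding of tuples. Given a list of numbers $u$, define
$$s\,a=\langle0,a\rangle,\qquad r_u\langle0,a\rangle=a,\qquad r_u\langle i,(b_1,\dots,b_{m_i})\rangle\simeq u_i\,b_1\cdots b_{m_i}\quad(i\in J).$$
On all other inputs let $r_u$ return $0$. Abbreviate $\sigma_{ij}[s,r_u]\,a_j$ by $\bar a_j$, with transport taken in the variable $X$. Put
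$$w_i(u)=\begin{cases}\lambda a_1\dots a_{m_i}.\ \langle i,(\bar a_1,\dots,\bar a_{m_i})\rangle&(i\in J),\\ \lambda a_1\dots a_{m_i}.\ u_i\,\bar a_1\cdots\bar a_{m_i}&(i\notin J).\end{cases}$$
Finally let $d(u)\simeq t\,w(u)$. The program $d$ does not depend on any environment. We use the uniformity of $t$ at three different PERs.

*Step 1: the tag of $d(u)$ is constant.* Fix $\eta$ and let $A=\eta(X)$. Form the tagged disjoint sum
$$A'=A+\sum_{i\in J}\prod_j[\![\sigma_{ij}]\!]\eta,$$
in which $A$ has tag $0$. Then $s:A\to A'$ is a morphism. If $u=u'$ in $\Gamma(A)$, then $r_u$ and $r_{u'}$ track the same morphism $A'\to A$. By (T2), $w(u)=w(u')$ in $\Gamma(A')$. Hence
$$d\text{ tracks a morphism }[\![\Gamma]\!]\eta\to A'.\tag{3}$$
By Lemma 6, the tag of $d(u)$ is a constant $i$, independent of $\eta$ and $u$.

*Step 2: $i\in J$.* Take $\eta=\top$ and $u_k=\lambda a_1\dots a_{m_k}.0$ for each $k$. Then $r_u$ is total. Every code $\sigma[s,r_u]$ is total too, since it is $r_u$, or $I$, or a double abstraction.

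Thus every $w_k(u)$ is defined on all lists of $m_k$ numbers, and for $k\in J$ its values have tag $k$. Let $B$ be the PER that relates any two numbers with tags in $J$. With $B$ for $X$ and $\top$ for the other variables, we have $w(u)\in\Gamma(B)$. So $d(u)\in B$, which means $i\in J$.

*Step 3: $d(u)$ decodes to $t\,u$.* Fix any $\eta$ and $u\in[\![\Gamma]\!]\eta$. Put $A=\eta(X)$ and $C=A^{r_u}$.

Consider the transport $\rho_k[r_u,s]u_k$ on arguments $a_j\in\sigma_{kj}(C)$. For $k\notin J$ it returns $u_k\bar a_1\cdots\bar a_{m_k}$, as $w_k(u)$ does. For $k\in J$ it returns $s(u_k\bar a_1\cdots\bar a_{m_k})$. This equals $\langle k,(\bar a_1,\dots,\bar a_{m_k})\rangle$ in $C$, because both have the same image under $r_u$.

Hence $w(u)=\Gamma[r_u,s]u$ in $\Gamma(C)$. Corollary 5 gives
$$r_u(d(u))=t\,u\quad\text{in }A.\tag{4}$$

Write $d(u)=\langle i,(b_1,\dots,b_{m_i})\rangle$ and let $t_j=\lambda u_1\dots u_n.\,b_j$. By (3) and (1), $t_j\in\mathcal U(\Gamma,\Delta_{ij}\vdash Z_{ij})$. Equation (4) is then (2). ∎

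### 5.3 The decomposition terminates

We use the term families of Berger and Schwichtenberg [BS]. Let $\mathrm{Tm}$ be the discrete PER of Gödel numbers of untyped λ-terms in the variables $x_1,x_2,\dots$. Let $\eta_0$ send every type variable to $F=\mathbb N\to\mathrm{Tm}$. Write $\hat x_k\in F$ for the constant function with value $x_k$.

We define morphisms $\uparrow_\rho:F\to[\![\rho]\!]\eta_0$ for negative $\rho$, and $\downarrow_\sigma:[\![\sigma]\!]\eta_0\to F$ for positive $\sigma$, by simultaneous induction.

- If $\rho=\sigma_1\to\dots\to\sigma_m\to Y$, then $(\uparrow_\rho p)\,a_1\cdots a_m\,k$ is the term formed by applying the term $p\,k$ to the terms $(\downarrow_{\sigma_1}a_1)k,\dots,(\downarrow_{\sigma_m}a_m)k$.
- If $\sigma^\circ=\rho_1\to\dots\to\rho_l\to Z$, then $(\downarrow_\sigma a)\,k$ is the term with binders $\lambda x_{k+1}\dots x_{k+l}$ and body
$$a\,(\uparrow_{\rho_1}\hat x_{k+1})\cdots(\uparrow_{\rho_l}\hat x_{k+l})\,(k+l).$$

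The second clause is well defined because $[\![\sigma]\!]\eta_0\subseteq[\![\sigma^\circ]\!]\eta_0$. We obtain a morphism $\mathrm{nf}:\mathcal U(\Gamma\vdash X)\to\mathrm{Tm}$ by setting
$$\mathrm{nf}(t)=t\,(\uparrow_{\rho_1}\hat x_1)\cdots(\uparrow_{\rho_n}\hat x_n)\,n.$$
Whenever (2) holds, substituting these arguments in it gives
$$\mathrm{nf}(t)=x_i\,\big(\lambda x_{n+1}\dots x_{n+l_{i1}}.\mathrm{nf}(t_1)\big)\cdots\big(\lambda x_{n+1}\dots x_{n+l_{im_i}}.\mathrm{nf}(t_{m_i})\big).\tag{5}$$

**Existence.** We show that $\mathrm{nf}(t)$ is a long normal form and that $t=[\![\lambda x_1\dots x_n.\mathrm{nf}(t)]\!]$ in $\mathcal U(\Gamma\vdash X)$. The proof is by induction on the length of $\mathrm{nf}(t)$, for all sequents at once. Decompose $t$ by Lemma 7. By (5), each $\mathrm{nf}(t_j)$ is shorter than $\mathrm{nf}(t)$, so the induction hypothesis applies to $t_j$. The two claims now follow from (5) and (2).

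**Uniqueness.** Let $N$ be a long normal form, with immediate components $N_j$. Then $t=[\![\lambda x_1\dots x_n.N]\!]$ satisfies (2) with $t_j=[\![\lambda x_1\dots x_{n+l_{ij}}.N_j]\!]$. By (5) and induction on $N$, we get $\mathrm{nf}(t)=N$. Since $\mathrm{nf}$ is a morphism into a discrete PER, distinct long normal forms have distinct denotations.

**Identity extension.** A simultaneous induction shows that $\langle\!\langle\sigma\rangle\!\rangle\eta\subseteq[\![\sigma]\!]\eta$ for positive $\sigma$, and $[\![\rho]\!]\eta\subseteq\langle\!\langle\rho\rangle\!\rangle\eta$ for negative $\rho$. The arrow cases follow from variance. At a quantifier, restrict the intersection to identity relations.

Conversely, let $\sigma$ be closed and positive, and let $t=t'$ in $[\![\sigma]\!]$. Both equal the denotation of one term, which is related to itself by the abstraction theorem. Relations are unions of products of classes, so $t$ and $t'$ are related. This proves Theorem C. ∎

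Neither hypothesis can be dropped from the identity extension statement. In Section 3 it fails at the positive type $\chi$, which has free variables. It also fails at the closed type $\kappa$, which has just one negative quantifier.

## 6. Proof of Theorem D

### 6.1 Inductive types

Since $X$ occurs only positively in $T$, the code $T[f,g]$ does not depend on $f$. We write it $T[g]$. Let $\mu=\bigcap_A\big((T(A)\to A)\to A\big)$, and fix $t\in\mu$. We first prove that
$$h(t\,\alpha)=t\,\beta\quad\text{in }B\tag{6}$$
for every homomorphism of $T$-algebras $h:(A,\alpha)\to(B,\beta)$.

Put $\nu=\lambda z.\langle1,z\rangle$. Call a PER $V$ *closed* if $\nu$ tracks a morphism $T(V)\to V$. By (T1), the intersection $W$ of all closed PERs is closed. Hence $t\nu\in W$.

For an algebra $(A,\alpha)$, the recursion theorem gives a code $r_\alpha$ with
$$r_\alpha\langle0,a\rangle=a,\qquad r_\alpha\langle1,z\rangle\simeq\alpha(T[r_\alpha]z).$$
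By the second equation, $A^{r_\alpha}$ is closed, and on this PER $\nu$ equals the transport of $\alpha$ along $a\mapsto\langle0,a\rangle$. Thus $W\subseteq A^{r_\alpha}$, so $r_\alpha:W\to A$ is a morphism. Corollary 5 gives $r_\alpha(t\nu)=t\alpha$ in $A$.

Let $W'$ be the restriction of $W$ to those $w$ with $h(r_\alpha w)=r_\beta w$ in $B$. For $z\in T(W')$, (T2) gives the following equalities in $B$:
$$h(r_\alpha(\nu z))=h(\alpha(T[r_\alpha]z))=\beta(T[h](T[r_\alpha]z))=\beta(T[r_\beta]z)=r_\beta(\nu z).$$
So $W'$ is closed, and $W'=W$. Taking $w=t\nu$ proves (6).

Initiality follows from (6) in the standard way (cf. [PA]). The algebra structure on $\mu$ is
$$\mathsf{in}=\lambda z.\lambda\alpha.\ \alpha\big(T[\lambda t.t\alpha]\,z\big).$$
For every algebra $(A,\alpha)$, the map $t\mapsto t\alpha$ is a homomorphism from $(\mu,\mathsf{in})$. Applying (6) to it gives $(t\,\mathsf{in})\,\alpha=t\alpha$. As $(A,\alpha)$ is arbitrary, $t\,\mathsf{in}=t$ in $\mu$. Any homomorphism $h:(\mu,\mathsf{in})\to(A,\alpha)$ therefore satisfies $ht=h(t\,\mathsf{in})=t\alpha$.

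### 6.2 Streams

The encoding of Boolean streams is
$$\mathsf{Str}=\forall W.\big(\forall X.\ X\to(X\to X)\to(X\to\mathsf{Bool})\to W\big)\to W.$$
Write $[x,f,o]$ for $\lambda k.\,k\,x\,f\,o$. The usual coalgebra structure gives $[x,f,o]$ the head $o\,x$ and the tail $[fx,f,o]$.

Let $o(n)$ be the Boolean "$n$ is a square", and let $f(n)=n+1$. Let $P$ be the set of codes of triples equal to $(0,f,o)$ when $X$ is interpreted by $\mathbb N$.

Suppose a triple in $P$ is also well typed when $X$ is interpreted by $A$. Then $A$ contains $0$ and is closed under successor, so its domain is $\mathbb N$. If $n=m$ in $A$, then $o(n+k)=o(m+k)$ for all $k$, which forces $n=m$. Hence $A=\mathbb N$.

As in Section 3, it follows that tupling is a family into the PER whose classes are $P$ and its complement. Put $f'(n)=n+2$ and $o'(n)=o(\lfloor n/2\rfloor)$. Applying $[0,f,o]$ and $[0,f',o']$ to this family shows that they differ in $[\![\mathsf{Str}]\!]$.

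Therefore $n\mapsto[n,f,o]$ and $n\mapsto[2n,f',o']$ are distinct coalgebra morphisms from $(\mathbb N,o,f)$ to $[\![\mathsf{Str}]\!]$. So the latter is not final. ∎

## 7. Proof of Theorem B

By Theorem C, $\mathsf{Nat}$ and $\mathsf{Bool}$ denote PERs computably isomorphic to the discrete natural numbers and Booleans, and their relational interpretations are equality. The programs below apply these isomorphisms silently.

Put
$$H(Y)=\mathsf{Nat}\to(Y\to Y)\to\mathsf{Bool},\qquad E=\forall W.\big(\forall Y.H(Y)\to W\big)\to W,$$
so that $E$ is the existential type in $\tau$. Write $[G]=\lambda k.\,k\,G$. Directly from the definitions,
$$\text{if }G=G'\text{ in }H(A)\text{ for some PER }A,\text{ then }[G]=[G']\text{ in }[\![E]\!].\tag{7}$$

We first find two elements of $[\![E]\!]$ that are not logically related. We then show that a program can choose between them according to the truth of any $\Pi^0_2$ statement. Finally we find a $\Pi^0_2$ property of the arguments of $\tau$ that isomorphisms preserve and relations do not.

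### 7.1 Two unrelated elements

The construction is in the spirit of Pitts's examples of the incompleteness of logical relations for existential types [Pt]. Given a code $G$, define Boolean tests $\psi_k$ and programs $f_{k,y}$ by
$$\psi_0(y)=\mathsf{true},\qquad f_{k,y}(z)=\begin{cases}y&\text{if }\psi_k(z),\\ z&\text{otherwise},\end{cases}\qquad\psi_{k+1}(y)=\big(G\,k\,f_{k,y}\ne G\,k\,I\big).$$
If $G\in H(A)$, then by induction each $\psi_k$ tracks a morphism from $A$ to the Booleans. In that case call $(A,G)$ *deep* if, for every $k$, some $y\in A$ passes $\psi_k$.

**Lemma 8.** *Let $(A,G)$ be deep.*

1. *If also $G\in H(B)$, then $(B,G)$ is deep.*
2. *If $R:A\leftrightarrow B$ and $(G,G')\in\langle\!\langle H\rangle\!\rangle R$, then $(B,G')$ is deep.*

*Proof.* Fix $k$ and choose $y\in A$ passing $\psi_{k+1}$. Thus $G\,k\,f_{k,y}\ne G\,k\,I$.

(1) If no element of $B$ passed $\psi_k$, then $f_{k,y}=I$ in $B\to B$. This contradicts $G\in H(B)$.

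(2) Let $\psi'_l$ be the tests of $G'$. By induction on $l$, $a\,R\,b$ implies $\psi_l(a)=\psi'_l(b)$. Suppose that no pair $a\,R\,b$ has $\psi_k(a)$ true. Then both $(f_{k,y},I)$ and $(I,I)$ lie in $R\to R$. Hence $G\,k\,f_{k,y}=G'\,k\,I=G\,k\,I$, a contradiction. So some $b\in B$ passes $\psi'_k$. ∎

Call $k$ the *level* of $\langle k,j\rangle$. For $m\in\mathbb N\cup\{\infty\}$, let $A_m$ be the PER whose classes are the levels below $m$. Let $G_m\,k\,f$ return false if $k+1\ge m$, and otherwise test whether $f\langle k,0\rangle$ has level $k+1$. Then $G_m\in H(A_m)$.

**Lemma 9.** *For finite $m$, $[G_m]=[G_0]$ in $[\![E]\!]$. However, $([G_\infty],[G_0])\notin\langle\!\langle E\rangle\!\rangle$.*

*Proof.* Let $1\le m<\infty$. The program $G_m$ calls $f$ only at levels below $m-1$. An element $f\in A_{m-1}\to A_{m-1}$ is defined there and never returns level $m-1$. So $G_m=G_{m-1}$ in $H(A_{m-1})$, and the first claim follows from (7).

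Let $P$ be the set of codes $G$ such that $(A,G)$ is deep for some $A$. By Lemma 8(1), a code $G\in H(A)$ lies in $P$ iff $(A,G)$ is deep. Interpret $W$ by the PER whose classes are $P$ and its complement, with its identity relation. Lemma 8(2) and symmetry show that $I$ is related to itself at $\forall Y.H(Y)\to W$. Consequently, if $\langle\!\langle E\rangle\!\rangle$ relates $[G]$ and $[G']$, then $G\in P$ iff $G'\in P$.

For $G_\infty$, induction shows that $\langle k,0\rangle$ passes $\psi_k$, so $G_\infty\in P$. The program $G_0$ is constantly false, so nothing passes its test $\psi_1$ and $G_0\notin P$. ∎

### 7.2 Branching on a $\Pi^0_2$ statement

**Lemma 10.** *From $e$ one can compute a code $G^e$ such that, in $[\![E]\!]$,*
$$[G^e]=\begin{cases}[G_\infty]&\text{if $\varphi_e$ is total},\\ [G_0]&\text{otherwise.}\end{cases}$$

*Proof.* Let $m$ be the least input on which $\varphi_e$ diverges, with $m=\infty$ if there is none. For $k<m$, let $n_k$ be the total number of steps needed to compute $\varphi_e(0),\dots,\varphi_e(k)$. Put
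$$B_k=\{\langle k,j\rangle:j\le2n_k+2\}.$$

To *vote* on $(k,f)$, run $f$ on all elements of $B_k$ in parallel. Stop when a strict majority of them have returned values of one level $l$. Return true iff $l=k+1$.

Define $G^e\,k\,f$ as follows. If $k<m$ and $n_k<f$, vote; otherwise return false. Here $f$ is read as a number, so the condition is decidable uniformly in $e$.

We now choose a PER on which the answers given without voting are correct. It need not be computable. Define $C_k\subseteq B_k$ for $k<m$ by
$$C_0=B_0,\qquad C_{k+1}=B_{k+1}\setminus\{f\,c_k:\ f\le n_k\text{ and }f\,c_k\text{ is defined}\},\qquad c_k=\min C_k.$$
At most $n_k+1\le n_{k+1}+1$ elements are removed from $B_{k+1}$. So each $C_k$ is a strict majority of $B_k$. Let $D$ be the PER with classes $C_k$ for $k<m$.

Let $f\in D\to D$ and $k<m$. Then $f$ maps $C_k$ into a single class $C_l$. The vote on $(k,f)$ terminates because $C_k$ is a majority. It finds the level $l$ because every strict majority meets $C_k$. If $f\le n_k$, then $l\ne k+1$ by the construction of $C_{k+1}$, so the vote would return false.

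Let $G'$ be a program that returns false for $k\ge m$ and always votes for $k<m$. Such a program exists for each $e$, although we do not compute it from $e$. The previous paragraph shows that $G^e=G'$ in $H(D)$.

Also $G'=G_m$ in $H(A_m)$, since every $f\in A_m\to A_m$ sends all of $B_k$ to a single level below $m$. By (7), $[G^e]=[G']=[G_m]$ in $[\![E]\!]$. Now apply Lemma 9. ∎

### 7.3 A uniform property that relations do not preserve

Let $\Gamma$ be the list of the two argument types of $\tau$. An element of $\Gamma(A)$ is a pair $u=(a,\Theta)$ with
$$a\in A,\qquad\Theta\in(A\to\mathsf{Nat})\to(\mathsf{Nat}\to A)\to\mathsf{Bool}.$$
From the codes $a,\Theta$, define Boolean tests $\theta_k$ and programs $p_k$, $s_{k,y}$ by
$$p_k(z)=\begin{cases}k&\text{if }\theta_k(z),\\0&\text{otherwise},\end{cases}\qquad s_{k,y}(n)=\begin{cases}y&\text{if }n=k,\\a&\text{otherwise},\end{cases}$$
$$\theta_0(y)=\mathsf{true},\qquad\theta_{k+1}(y)=\theta_k(y)\wedge\Theta\,p_k\,s_{k,y}.$$
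Call $(A,u)$ *marked* if $\Theta\,(\lambda z.0)\,(\lambda n.a)$ is false and some $y\in A$ passes every test $\theta_k$.

By induction, each $\theta_k$ is a morphism on $A$ that depends only on the class of $u$. Transport along an isomorphism $g$ replaces $u$ by
$$\big(ga,\ \lambda p.\lambda s.\,\Theta\,(p\circ g)\,(g^{-1}\circ s)\big).$$
By the same induction, the tests of this pair take the value $\theta_k(y)$ at $gy$. So being marked depends only on $A$ and the class of $u$, and is invariant under isomorphism.

Being marked appears to depend on $A$. The next lemma shows that the codes in $u$ already determine it.

**Lemma 11.** *From $u$ one can compute an index $e(u)$ such that, for every $A$ with $u\in\Gamma(A)$, the function $\varphi_{e(u)}$ is total iff $(A,u)$ is not marked.*

*Proof.* For each number $y$, the recursion theorem gives a computation $c_y$, uniformly in $u$ and $y$, that may refer to its own running time $k(y)\in\mathbb N\cup\{\infty\}$. Note that "$k(y)=l$" is decidable for finite $l$. The computation $c_y$ evaluates $\Theta\,p\,s$ and halts iff the result is false. The programs $p$ and $s$ are as follows.

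- $s(n)$ returns $y$ if $k(y)=n$, and $a$ otherwise.
- $p(z)$ runs through $l=0,1,2,\dots$. At stage $l$, if $k(y)=l$, it returns $p_l(z)$. Otherwise it returns $0$ if $\theta_l(z)$ is false, and continues if $\theta_l(z)$ is true.

Assume that $u\in\Gamma(A)$ and that $\Theta\,(\lambda z.0)\,(\lambda n.a)$ is false.

Suppose $(A,u)$ is not marked. Then every $z\in A$ fails some test. If $k(y)=\infty$, then $p=\lambda z.0$ in $A\to\mathsf{Nat}$ and $s=\lambda n.a$ in $\mathsf{Nat}\to A$. So $\Theta\,p\,s$ is false and $c_y$ halts, a contradiction. Hence $c_y$ halts for every number $y$.

Suppose instead that $y\in A$ passes every test. If $k(y)=k$ is finite, then $s=s_{k,y}$ in $\mathsf{Nat}\to A$. Also $p=p_k$ in $A\to\mathsf{Nat}$, because an element that fails an earlier test fails $\theta_k$. Since $y$ passes $\theta_{k+1}$, the value $\Theta\,p\,s$ is true. So $c_y$ does not halt, a contradiction. Hence $c_y$ diverges for this $y$.

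Define $\varphi_{e(u)}(y)$ to evaluate $\Theta\,(\lambda z.0)\,(\lambda n.a)$, halt if the result is true, and run $c_y$ otherwise. ∎

### 7.4 The counterexample

Put
$$t=\lambda a.\lambda\Theta.\ [G^{e(a,\Theta)}].$$
Let $u\in\Gamma(A)$. By Lemmas 10 and 11, $t\,u=[G_0]$ in $[\![E]\!]$ if $(A,u)$ is marked, and $t\,u=[G_\infty]$ otherwise. Hence $t\in[\![\tau]\!]$, and $t$ is invariant along all isomorphisms. By Lemma 3 it is dinatural.

Let $A$ and $B$ be the discrete PERs on $\{0\}$ and $\{0,1\}$, and let $R=\{(0,0)\}:A\leftrightarrow B$. Define $u=(0,\Theta)\in\Gamma(A)$ and $u'=(0,\Theta')\in\Gamma(B)$ by
$$\Theta\,p\,s=\mathsf{false},\qquad\Theta'\,p\,s=\big(s(p(1))=1\big).$$
If $s$ and $s'$ are related at $\mathsf{Nat}\to R$, then $s'$ is constantly $0$. So $\Theta'\,p'\,s'$ is false for every $p'\in B\to\mathsf{Nat}$. Thus $u$ and $u'$ are related.

The pair $(A,u)$ is not marked, because $\theta_1(0)$ is false. The pair $(B,u')$ is marked. Indeed, $\Theta'\,(\lambda z.0)\,(\lambda n.0)$ is false. Moreover, if $1$ passes $\theta_k$, then $s_{k,1}(p_k(1))=s_{k,1}(k)=1$, so $1$ passes $\theta_{k+1}$.

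If $t$ were related to itself, then $\langle\!\langle E\rangle\!\rangle$ would relate $t\,u=[G_\infty]$ to $t\,u'=[G_0]$. This contradicts Lemma 9 and proves Theorem B. ∎

The counterexample takes its values in an existential type. We leave open whether, in Kleene's model, an element of a closed type $\sigma\to\mathsf{Bool}$ can separate two elements related by $\langle\!\langle\sigma\rangle\!\rangle$.
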